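\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\na}{\nabla}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Mass quantization and soliton resolution for vortices]
{Mass quantization and soliton resolution for high-spin vortices of the $L^2$-critical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing cubic nonlinear Schr\"odinger equation in $\R^2$ for solutions of spin $m$. Let $\M_m$ be the mass of the ground state $Q_m$ in this class. For every $\delta>0$ and all large $m$, we classify the asymptotic dynamics in the whole range of masses below $(2-\delta)\M_m$. First, every solution with nonpositive energy that exists for all times is a solitary wave. Second, if an $H^1$ solution of any size concentrates a mass less than $(2-\delta)\M_m$ at its blow-up time, then it concentrates exactly $\M_m$, with profile $Q_m$. Third, global solutions of finite variance scatter or resolve into one soliton and a free wave. No closeness to the ground state and no spectral property is assumed, and the constant $2$ is optimal. The proof rests on an exact third order virial identity and on a mean value inequality for the localized variance.
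\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and formulation of main results}

\subsection{Introduction}

This paper deals with the equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^2u=0,\qquad x\in\R^2. \tag{NLS}
\end{equation}
It is locally well-posed in $H^1$ (see \cite{C03}) and conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
\mathcal E(u)=\frac12\|\na u\|_{L^2}^2-\frac14\|u\|_{L^4}^4 .
\]
The mass is invariant under the scaling of the equation. In $\Sigma=\{u\in H^1: xu\in L^2\}$ one also has the virial identity $\frac{d^2}{dt^2}\|xu\|_{L^2}^2=16\mathcal E(u)$ and the pseudo-conformal symmetry
\begin{equation}\label{pc}
P_Tu(t,x)=\frac1{T-t}\,u\Big(\frac1{T-t},\frac x{T-t}\Big)e^{-\frac{i|x|^2}{4(T-t)}} .
\end{equation}

Two conjectures describe the solutions that do not scatter. The {\it mass quantization conjecture} of Merle and Rapha\"el \cite{MR05} says that a blow-up solution concentrates at finitely many points and converges in $L^2$ elsewhere. In its strong form, the concentrated masses should be sums of masses of solitary waves. The {\it soliton resolution conjecture} is the analogous statement for global solutions. The two are linked by \eqref{pc}.

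Let $Q$ be the positive radial solution of $\Delta Q-Q+Q^3=0$. At the mass of $Q$, the non-scattering solutions were classified by Merle \cite{M93} and Dodson \cite{D23}. Slightly above this mass, Merle and Rapha\"el \cite{MR04,MR05,MR06} proved that the blow-up profile is $Q$, that the concentrated mass is $\|Q\|_{L^2}^2$, and that zero energy solutions of finite variance blow up unless they are solitary waves. Their theory uses a spectral property, verified with numerical help in \cite{FMR06}. See also Fan \cite{F21} for $L^2$ data.

At larger mass, solutions with several bubbles were constructed in \cite{M90,MaR18}. Cao, Su and Zhang \cite{CSZ} proved, under conditions on the parameters, that the solutions of \cite{M90} are unique among those converging at a low rate to the given sum of bubbles. One of their motivations is the quantization conjecture. The present paper starts from the question that such uniqueness theorems leave aside: must a bubble be a soliton at all?

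For general data of large mass there has been much recent progress. Kwak and Kwon \cite{KK26} excluded the self-similar rate and, for radial data, proved a log-log bound. L.~Zhang \cite{Z26} proved that every $H^1$ blow-up solution concentrates at finitely many points, each carrying at least the mass of $Q$. These results identify neither the concentrated masses nor the profiles. Since the work of Nawa \cite{N99}, the profiles are known to be related to global solutions of zero energy. What is missing is a {\it Liouville theorem}, in the spirit of Martel and Merle \cite{MM00}, saying that such solutions are solitary waves. For self-dual equations this is automatic, and it leads to soliton resolution \cite{KKO}. For \eqref{NLS} the zero energy functions of a given mass above the threshold form a hypersurface, and to our knowledge no Liouville theorem is known beyond a small neighborhood of the threshold.

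We prove such a theorem, in an asymptotically optimal range of masses, for vortices of large spin. For an integer $m\ge1$, let $H^1_m$ and $\Sigma_m$ be the subspaces of $H^1$ and $\Sigma$ formed by the functions $f(r)e^{im\vartheta}$, where $(r,\vartheta)$ are polar coordinates. They are invariant under the flow. The argument of Weinstein \cite{W83} gives the sharp inequality
\begin{equation}\label{GN2}
\|u\|_{L^4}^4\le\frac2{\M_m}\|u\|_{L^2}^2\|\na u\|_{L^2}^2,\qquad u\in H^1_m,
\end{equation}
and an optimizer $Q_m$ with positive radial part such that
\[
\Delta Q_m-Q_m+|Q_m|^2Q_m=0,\qquad \|Q_m\|_{L^2}^2=\M_m .
\]
We fix one such {\it vortex ground state} and write
\[
Q_{\lambda,\theta}(x)=e^{i\theta}\lambda^{-1}Q_m(x/\lambda).
\]
Mizumachi \cite{Mi05,Mi07} showed that for large $m$ it is a thin ring whose cross-section is the one-dimensional soliton. Vortex collapse was studied by Fibich and Gavish \cite{FG08}. Simpson and Zwiers \cite{SZ11} constructed log-log blow-up near $Q_1$ and described the difficulties that arise for $m\ge2$.

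\medskip
{\bf Notations.} The positive constants $c,C$ may change from line to line. We write $\langle f,g\rangle=\int\bar fg$, and $f_1,f_2$ for the real and imaginary parts of a function $f$ where this is indicated. We set $\Sigma^4=\{u\in H^4:|x|^4u\in L^2\}$.

\subsection{Formulation of main results}

Fix $\delta\in(0,1)$. The following statements hold for all $m\ge m_0$, where $m_0$ depends only on $\delta$.

\begin{theorem}[Liouville theorem]\label{Thm-L}
Let $u\in C(\R;H^1_m)$ be a solution to \eqref{NLS} with
\[
\mathcal E(u)\le0,\qquad 0<\|u\|_{L^2}^2\le(2-\delta)\M_m .
\]
Then $u(t)=Q_{\lambda,\theta+t/\lambda^2}$ for some constants $\lambda>0$ and $\theta\in\R$.
\end{theorem}

No bound on the gradient, compactness or decay is assumed here. In the next result the total mass is arbitrary.

\begin{theorem}[Mass quantization and universality of the profile]\label{Thm-B}
Let $u\in C([0,T);H^1_m)$ be a solution to \eqref{NLS} that blows up at time $T<\infty$. Assume that
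\[
\M_c:=\lim_{R\to0}\limsup_{t\to T}\int_{|x|\le R}|u(t)|^2dx<(2-\delta)\M_m .
\]
Then $\M_c=\M_m$. Moreover, with $\lambda(t)=\|\na Q_m\|_{L^2}/\|\na u(t)\|_{L^2}$, there are $u^*\in L^2$ and $\theta(t)\in\R$ such that, as $t\to T$,
\begin{equation}\label{res-B}
\|u(t)-Q_{\lambda(t),\theta(t)}-u^*\|_{L^2}
+\lambda(t)\|\na(u(t)-Q_{\lambda(t),\theta(t)})\|_{L^2}
+\frac{\lambda(t)}{\sqrt{T-t}}\to0 .
\end{equation}
\end{theorem}

\begin{theorem}[Soliton resolution]\label{Thm-G}
Let $u\in C([0,\infty);\Sigma_m)$ be a solution to \eqref{NLS} with $\|u\|_{L^2}^2<(2-\delta)\M_m$ or, more generally, with
\[
\lim_{R\to0}\limsup_{t\to\infty}\int_{|x|\le Rt}|u(t)|^2dx<(2-\delta)\M_m .
\]
Then there is $u_+\in L^2$ such that, as $t\to\infty$, either $\|u(t)-e^{it\Delta}u_+\|_{L^2}\to0$, or
\[
\|u(t)-Q_{\lambda(t),\theta(t)}-e^{it\Delta}u_+\|_{L^2}\to0
\]
for some $\theta(t)\in\R$ and $\lambda(t)=o(\sqrt t)$.
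\end{theorem}

As a consequence, the solutions without radiation are unique up to symmetries, with no assumption on their profile or on a rate of convergence.

\begin{corollary}\label{Cor}
Let $u$ be a solution to \eqref{NLS} in $\Sigma_m$ with $0<\|u\|_{L^2}^2<(2-\delta)\M_m$.

$(i)$ If $u$ blows up at time $T$ and $u^*=0$, then $u=P_T(Q_{\lambda,\theta+t/\lambda^2})$ for some $\lambda,\theta$. If $u$ is global forward in time and $u_+=0$, then $u=Q_{\lambda,\theta+t/\lambda^2}$.

$(ii)$ If $\mathcal E(u)\le0$ and $u$ is not one of these solitary waves, then $u$ blows up in finite time in both directions.
\end{corollary}

\begin{remark}
$(i)$ The constant $2$ cannot be increased. Minimization on the nodal Nehari set, as in \cite{BW93}, gives a solitary wave in $H^1_m$ whose radial part changes sign. Testing with two disjoint thin rings of nearly the same radius shows that its mass is $(2+o(1))\M_m$ as $m\to\infty$. By \eqref{pc} this is also a blow-up mass.

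$(ii)$ The number $m_0$ comes from a compactness argument and is not explicit. Small spins, and in particular the radial case, are not covered.

$(iii)$ Theorem \ref{Thm-L} uses only classical tools. The other statements also use \cite[Theorem 1.1]{KK26}, recalled in Theorem \ref{Thm-KK}.
\end{remark}

\subsection{Strategy of the proof}

{\bf Step 1.} Localization. Localized virial estimates go back to Ogawa and Tsutsumi \cite{OT91}. We show that the variance truncated at radius $R$, averaged over a time interval of length comparable to $R^2$, is almost nonincreasing in $R$. This bounds the variance by $\|\na u\|_{L^2}^{-2}$ and gives a Harnack inequality for $\|\na u\|_{L^2}$. In particular, the solutions in Theorem \ref{Thm-L} are localized and regular.

{\bf Step 2.} Third order virial identity. The one-dimensional cubic equation has a conserved density with three derivatives \cite{ZS72}. We integrate its analogue against the weight $r^{1/3}$. For exactly this weight, the error caused by the geometry cancels with the one caused by the weight. What remains consists of two nonnegative terms and one term that is quadratic in $u$. The same power appears in the generalized Pohozaev identity of Shioji and Watanabe \cite{SW13} for stationary solutions.

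{\bf Step 3.} Quantization of the mass. As $m\to\infty$, a solution splits into rings that evolve by the one-dimensional equation. The identity of Step 2 and a one-dimensional virial inequality force a single ring with the mass of the soliton.

{\bf Step 4.} Rigidity. The solution is now close to $Q_m$ at all times. A modulated version of the same identity gives a bounded functional that increases strictly unless the solution is the solitary wave. This replaces the spectral property.

Section \ref{Sec-var} contains the variational preliminaries. Step 1 is carried out in Section \ref{Sec-loc}, and Steps 2--4 in Section \ref{Sec-third}. The main results are proved in Section \ref{Sec-main}. Three tools are collected in the Appendix.

\section{Reduced equation and one-dimensional limit}\label{Sec-var}

\subsection{Reduced equation}

Let $m\ge5$ and set
\[
\nu=\sqrt{m^2-\tfrac14},\qquad y=\frac r\nu,\qquad u=y^{-1/2}\psi(t,r)e^{im\vartheta}.
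\]
Then \eqref{NLS} becomes
\begin{equation}\label{red}
i\psi_t+\psi_{rr}-y^{-2}\psi+y^{-1}|\psi|^2\psi=0,\qquad r>0 .
\end{equation}
Integrals of reduced functions are taken with respect to $dr$. We put
\[
\rho=|\psi|^2,\qquad j=\im(\bar\psi\psi_r),\qquad \ee=|\psi_r|^2+y^{-2}\rho,
\]
\[
M=\int\rho,\qquad K=\int\ee,\qquad N=\int\frac{\rho^2}y,\qquad E=K-\frac N2,\qquad \ell=K^{-1/2}.
\]
Up to the common factor $2\pi\nu$, the quantities $M,K,N,E$ equal $\|u\|_{L^2}^2$, $\|\na u\|_{L^2}^2$, $\|u\|_{L^4}^4$ and $2\mathcal E(u)$. The scaling acts by $f\mapsto\lambda^{-1/2}f(\cdot/\lambda)$. With $M_*=\M_m/(2\pi\nu)$, inequality \eqref{GN2} reads
\begin{equation}\label{GN}
N\le\frac{2M}{M_*}K .
\end{equation}
Let $q>0$ be the reduced function of $\sqrt2Q_m(\sqrt2x)$, so that
\[
q''-y^{-2}q+y^{-1}q^3=2q,\qquad M(q)=M_*,\qquad K(q)=2M_*,\qquad E(q)=0 .
\]
We shall use the following consequence of \eqref{GN} and of its Euler--Lagrange equation.
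\begin{equation}\label{opt}
\parbox{0.84\textwidth}{If $f\ne0$, $M(f)\le M_*$ and $E(f)\le0$, then $M(f)=M_*$, $E(f)=0$, and $e^{i\omega t}f$ solves \eqref{red} for some $\omega>0$.}
\end{equation}

Integrating $\rho_r$ and $(\rho/y)_r$ gives $\rho\le(MK)^{1/2}$ and $\rho/y\le K$. Hence, for $B\ge1$,
\begin{equation}\label{tails}
\int_{y\le\ell/B}\frac{\rho^2}y\le\frac K{B^2},\qquad
\int_{y\ge B\ell}\frac{\rho^2}y\le\frac{M^{3/2}K}B .
\end{equation}

\begin{lemma}\label{Lem-conc}
For every $\bar M$ there is $B=B(\delta,\bar M)$, independent of $m$, such that
\[
\int_{\ell/B\le y\le B\ell}\rho\ge\Big(1-\frac\delta2\Big)M_*
\qquad\text{whenever } 0<M\le\bar M\text{ and }E\le K/B .
\]
\end{lemma}

{\bf Proof.} Take a cutoff $\zeta(y)$ supported in $[\ell/B,B\ell]$, equal to $1$ on $[\ell/\sqrt B,\sqrt B\ell]$, with $|y\zeta'|\le C/\log B$. As $B\to\infty$ we have $K(\zeta\psi)\le(1+o(1))K$. By \eqref{tails}, $N(\zeta\psi)\ge(2-o(1))K$. Now apply \eqref{GN} to $\zeta\psi$. \hfill$\square$

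\subsection{One-dimensional limit}\label{Sub-prof}

Let $m_n\to\infty$, and let $f_n$ be reduced functions with $M(f_n)+K(f_n)\le C$. Extended by zero, they are bounded in $H^1(\R)$. We apply the profile decomposition in $H^1(\R)$ (see \cite{HK05}) and keep the profiles located at $r\approx\nu_n$. Along a subsequence, this gives at most countably many sequences $r_n^k$ and nonzero $U^k\in H^1(\R)$ such that
\[
\frac{r^k_n}{\nu_n}\to y_k\in(0,\infty),\qquad |r_n^k-r_n^l|\to\infty\ \ (k\ne l),\qquad f_n(r_n^k+\cdot)\rightharpoonup U^k,
\]
and
\begin{equation}\label{complete}
f_n(r_n+\cdot)\rightharpoonup0\quad\text{if }\ \frac{r_n}{\nu_n}\to y_*\in(0,\infty)\ \text{ and }\ |r_n-r_n^k|\to\infty\text{ for all }k .
\end{equation}
Property \eqref{complete} implies
\begin{equation}\label{L4}
\int g(y)|f_n|^4\to\sum_kg(y_k)\int_\R|U^k|^4\qquad\text{for all }g\in C_c(0,\infty).
\end{equation}
Set $\mu_k=y_k^{-2}$ and
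\[
M_k=\int_\R|U^k|^2,\qquad K_k=\int_\R|U^k_x|^2,\qquad N_k=\frac1{y_k}\int_\R|U^k|^4,
\]
\[
E_k=K_k+\mu_kM_k-\frac{N_k}2,\qquad a_k=\frac{M_k}{4\sqrt3}.
\]
By \eqref{tails}, \eqref{L4} and lower semicontinuity,
\begin{equation}\label{decouple}
N(f_n)\to\sum N_k,\qquad \sum M_k\le\liminf M(f_n),\qquad \sum E_k\le\liminf E(f_n).
\end{equation}
The sharp inequality $\|U\|_{L^4}^4\le3^{-1/2}\|U\|_{L^2}^3\|U_x\|_{L^2}$ on $\R$ gives
\begin{equation}\label{GN1}
N_k\le4a_k(\mu_kM_kK_k)^{1/2},\qquad E_k\ge(1-a_k^2)\mu_kM_k .
\end{equation}
Let $S(x)=\sqrt6\operatorname{sech}(\sqrt3x)$. Then
\[
S''-3S+S^3=0,\qquad \int S^2=\int (S')^2=4\sqrt3,\qquad \int S^4=16\sqrt3 .
\]
If $a_k=1$ and $E_k=0$, the case of equality in \eqref{GN1} shows that $U^k=y_k^{-1/2}S(\cdot/y_k)$ up to a phase and a translation.

The next lemma contains a version of the limit found in \cite{Mi05}.

\begin{lemma}\label{Lem-lim}
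$(i)$ $M_*\to4\sqrt3$ as $m\to\infty$.

$(ii)$ If $m_n\to\infty$, $E(f_n)\le0$, $M(f_n)\to4\sqrt3$ and $K(f_n)\to8\sqrt3$, then $e^{-i\theta_n}f_n(r_n+\cdot)\to S$ in $H^1(\R)$ for some $\theta_n$ and $r_n$ with $r_n/\nu_n\to1$.

$(iii)$ There are $\bar r=\bar r(m)$ with $\bar r/\nu\to1$ and $q(\bar r+\cdot)\to S$ in $H^1(\R)$. For large $m$,
\begin{equation}\label{qdecay}
(y^{10}+y^{-10})\sum_{l=0}^3|\partial_r^lq|\le C(1+|r-\bar r|)^{-3}.
\end{equation}
\end{lemma}

{\bf Proof.} $(i)$ Testing \eqref{GN} on a truncation of $S(r-\nu)$ gives $\limsup M_*\le4\sqrt3$. Now decompose $q$, rescaled so that $K=1$. Since $N=2$, there is at least one profile. Since $\sum E_k\le0$, \eqref{GN1} shows that some $a_k\ge1$. This gives the lower bound.

$(ii)$ In the same way, along any subsequence there is exactly one profile, with $a_1=1$ and $E_1=0$. Then
\[
K_1+\mu_1M_1\le\lim K(f_n)\le\tfrac12\lim N(f_n)=\tfrac12N_1=K_1+\mu_1M_1=8\sqrt3\mu_1 .
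\]
So $y_1=1$, and the convergence is strong.

$(iii)$ The first claim follows from $(ii)$. In particular $q\le1$ for $|r-\bar r|\ge C$. There $y^{-1}q^2\le\frac12y^{-2}+\frac12$, so $q''\ge\frac{\nu^2}{2r^2}q$. Comparison with $(r/\bar r)^{\pm\nu/2}$ yields
\[
q\le C\exp\big(-\tfrac\nu2|\log(r/\bar r)|\big).
\]
The equation gives the same bound for $q',q'',q'''$ with $\nu/4$ in place of $\nu/2$. This implies \eqref{qdecay}. \hfill$\square$

\section{Localized virial functionals}\label{Sec-loc}

In this section we use the time $\tau=2t/\nu$. For a weight $\phi(y)$, the virial identities for \eqref{red} are $\frac d{d\tau}\int\phi\rho=\int\phi'j$ and
\begin{equation}\label{vir}
\frac{d^2}{d\tau^2}\int\phi\rho=\mathcal B[\phi]:=\int\Big(\phi''|\psi_r|^2+\frac{\phi'}y\frac\rho{y^2}-\frac14\Big(\phi''+\frac{\phi'}y\Big)\frac{\rho^2}y-\frac{\phi''''}{4\nu^2}\rho\Big).
\end{equation}
In particular $\mathcal B[y^2]=2E$.

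We consider an $H^1$ solution $\psi\ne0$ on a $\tau$-interval $I$ such that, for some $y_0\in(0,\infty]$,
\begin{equation}\label{hyp}
M\le\bar M,\qquad \sup_{\tau\in I}\int_{y\le y_0}\rho\le(2-\delta)M_* .
\end{equation}
We set $E_*=\max(E,0)+y_0^{-2}$. The spin $m$ is large depending only on $\delta$. Constants depend on $\delta$ and $\bar M$, but not on $m$, $y_0$ or $\psi$.

Fix a smooth $\varphi>0$ on $(0,\infty)$ such that $\varphi=y^2-y^{22}$ near $0$, $\varphi$ is a multiple of $y^{-2}$ near infinity, and $\varphi''<2$ everywhere. Define
\[
\varphi_R=R^2\varphi(y/R),\qquad \sigma_R=\min\{1,(y/R)^{20}\},\qquad V_R=\int\varphi_R\rho,\qquad D_R=\int\sigma_R\ee .
\]
For dyadic $\xi$, let $\mathfrak m_\xi$ be the mass in the shell $\xi\le y\le2\xi$.

\subsection{Concavity of the localized variance}

\begin{lemma}\label{Lem-conca}
If $E_*R^2\le c$, then at each time when $\ell\le R$ we have $\ell^2\le CV_R$ and
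\begin{equation}\label{conca}
V_R''\le CE_*-cD_R+C\mathcal R_R,\qquad
\mathcal R_R:=\sum_{\xi\le CR}\Big(\frac\xi R\Big)^{20}\frac{\mathfrak m_\xi^3}{\xi^2}\le C\frac{V_R^3}{R^8}.
\end{equation}
\end{lemma}

{\bf Proof.} Since $E\ell^2\le c$, Lemma \ref{Lem-conc} applies. It gives $\ell^2\le CV_R$.

Let $\Phi=y^2-\varphi_R$, so that $V_R''=2E-\mathcal B[\Phi]$. Both $\Phi''$ and $\Phi'/y$ are comparable to $\sigma_R$, and $|\Phi''''|\le C\sigma_Ry^{-2}$, with absolute constants. Choose $Y\ge B$ such that $\Phi''$ and $\Phi'/y$ are within $\delta/4$ of $2$ for $y\ge YR$. Decreasing $c$, we may assume $y_0\ge4YR$.

Let $\zeta$ be a cutoff supported in $[YR,y_0]$, equal to $1$ on $[2YR,y_0/2]$, with $|y\zeta'|\le10$. By \eqref{hyp} and Lemma \ref{Lem-conc}, $M(\zeta\psi)\le(1-\delta/2)M_*$. Thus \eqref{GN} gives, for large $\nu$,
\[
\frac14\int\Big(\Phi''+\frac{\Phi'}y\Big)\zeta^4\frac{\rho^2}y
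\le\Big(2+\frac\delta4\Big)\Big(1-\frac\delta2\Big)K(\zeta\psi)\le\Big(2-\frac\delta2\Big)\int_{y\ge YR}\ee .
\]
The term with $\Phi''''$ is $O(\nu^{-2})D_R$. Hence, for $\nu$ large depending only on $\delta$,
\[
\mathcal B[\Phi]\ge cD_R-C\int(1-\zeta^4)\sigma_R\frac{\rho^2}y .
\]
Let $\mathfrak k_\xi$ be the integral of $\ee$ over the shell $\xi\le y\le2\xi$. On this shell $\rho\le C(\mathfrak m_\xi\mathfrak k_\xi)^{1/2}$, so for any $\eta>0$
\[
\int_{\xi\le y\le2\xi}\frac{\rho^2}y\le\eta\,\mathfrak k_\xi+C_\eta\,\xi^{-2}\mathfrak m_\xi^3 .
\]
We sum over $\xi\le2YR$ and $\xi\ge y_0/4$, with $\eta$ small. The second range contributes at most $Cy_0^{-2}$ to the error. This proves the first inequality in \eqref{conca}. The second follows from $\mathfrak m_\xi\le C\xi^{-2}V_R$ for $\xi\le2YR$. \hfill$\square$

\subsection{Mean value inequality}

\begin{theorem}\label{Thm-mv}
There are $L,C,\ve_0>0$ such that the following holds. Assume $R\ge C\ell(\tau_0)$, $E_*R^2\le\ve_0$ and $[\tau_0-LR^2,\tau_0+LR^2]\subset I$. Then
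\begin{equation}\label{mv}
\ell(\tau)^2+V_R(\tau)\le C\big(\ell(\tau_0)^2+E_*R^4\big)\qquad\text{for }|\tau-\tau_0|\le LR^2 .
\end{equation}
\end{theorem}

{\bf Proof.} Take $\tau_0=0$. We have $|\varphi_{2R}-\varphi_R|\le C_0R^4\sigma_{2R}y^{-2}$, and so
\begin{equation}\label{scale}
V_{2R}-V_R\le C_0R^4D_{2R}.
\end{equation}
Fix $L$ with $cL^2\ge4C_0$, where $c$ is the constant in front of $D_R$ in \eqref{conca}. Let $I_R=[-LR^2,LR^2]$, let $\bar V_R$ be the mean of $V_R$ on $I_R$, and set $v_R=V_R(0)+E_*R^4$.

{\bf Step 1.} We claim that there is $\ve_1>0$ such that, if $I_R\subset I$, $\ell(0)<R$ and $v_R\le\ve_1R^2$, then
\begin{equation}\label{step1}
\ell<R\ \text{ and }\ V_R\le Cv_R\ \text{ on }I_R,\qquad v_R\le C(\bar V_R+E_*R^4).
\end{equation}
Let $\Gamma>1$, and let $J\ni0$ be the largest subinterval of $I_R$ on which $V_R\le\Gamma v_R$. Take $\ve_1$ small depending on $\Gamma$. As long as $\ell\le R$ in $J$ we have $\ell^2\le C\Gamma\ve_1R^2$, so by continuity $\ell<R$ on $J$. Then \eqref{conca} gives on $J$
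\[
V_R''\le\beta:=CE_*+C\Gamma^3\ve_1^2v_RR^{-4}\le C_1v_RR^{-4},
\]
with $C_1$ independent of $\Gamma$. We choose $\Gamma=3+C_1L^2$.

By time reversal we may assume $V_R'(0)\ge0$. Then $V_R\le(1+\frac12C_1L^2)v_R$ at the negative times of $J$, so $-LR^2\in J$. Since $V_R(-LR^2)\ge0$, we get
\[
LR^2V_R'(0)\le\big(1+\tfrac12C_1L^2\big)v_R .
\]
Thus $V_R\le(2+C_1L^2)v_R$ at the positive times of $J$, and $J=I_R$.

Finally, $V_R+\frac\beta2(L^2R^4-\tau^2)$ is concave and nonnegative on $I_R$. Its mean is therefore at least half its value at $0$, so $V_R(0)\le2\bar V_R+\beta L^2R^4$. For small $\ve_1$ this proves \eqref{step1}.

{\bf Step 2.} We claim that, if the assumptions of Step 1 hold for $2R$, then
\begin{equation}\label{step2}
\bar V_{2R}\le\bar V_R+C\big(E_*R^4+R^{-4}v_{2R}^3\big).
\end{equation}
Let $h=LR^2$. The mean of $V_{2R}$ on $I_{2R}=[-4h,4h]$ minus its mean on $I_R=[-h,h]$ equals $\int\mathsf k\,V_{2R}''\,d\tau$, where
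\[
\mathsf k(\tau)=\frac{(4h-|\tau|)_+^2}{16h}-\frac{(h-|\tau|)_+^2}{4h}.
\]
We have $0\le\mathsf k\le h$, and $\mathsf k\ge h/8$ on $I_R$. By \eqref{conca} and \eqref{step1}, the difference is at most
\[
-\frac{cL^2R^4}4\cdot\frac1{2h}\int_{I_R}D_{2R}\,d\tau+C\big(E_*R^4+R^{-4}v_{2R}^3\big).
\]
Adding the mean of \eqref{scale} over $I_R$ gives \eqref{step2}.

{\bf Step 3.} Since $\sum_{i\in\mathbb Z}\varphi(2^iy)\le C$, the sum of $V_{R'}(0)/(R')^2$ over $R'\in2^{\mathbb Z}R$ is at most $C\bar M$. So, if $R/\ell(0)$ is large depending on $\ve_0$, there is $R_0=2^{-n}R$ with $n\ge0$ and
\[
\ell(0)<R_0\le C(\ve_0)\ell(0),\qquad V_{R_0}(0)\le\ve_0R_0^2 .
\]
Put $R_i=2^iR_0$ and $d_i=\ve_0R_0^2+E_*R_i^4$. Note that $d_i\le2\ve_0R_i^2$ for $i\le n$. We show by induction that $v_{R_i}\le C_2d_i$ for $0\le i\le n$, with $C_2$ independent of $\ve_0$.

This is clear for $i=0$. Assume it for the indices less than $i$. Since $\varphi_{2R}\le C\varphi_R$, we have $v_{R_l}\le CC_2d_l$ for $l\le i$. For small $\ve_0$, Steps 1 and 2 apply at these radii and give
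\[
v_{R_i}\le C(\bar V_{R_i}+E_*R_i^4)\le Cd_i+CC_2^3\sum_{l\le i}R_l^{-4}d_l^3\le C(1+C_2^3\ve_0^2)d_i .
\]
The induction closes if $C_2=2C$ and $C_2^3\ve_0^2\le1$. The case $i=n$, \eqref{step1} and Lemma \ref{Lem-conca} give \eqref{mv}. \hfill$\square$

\begin{corollary}\label{Cor-loc}
Let $\psi$ be an $H^1$ solution on $\R$ with $E\le0$ and $0<M\le(2-\delta)M_*$, rescaled so that $K(0)=1$. Then $E=0$, and at all times
\begin{equation}\label{unif}
\int yj=0,\qquad C^{-1}\le K\le C,\qquad \int y^8\rho\le C,
\end{equation}
where $C$ depends only on $\delta$. Moreover, $u$ is bounded and continuous in $\Sigma^4$.
\end{corollary}

{\bf Proof.} Here \eqref{hyp} holds with $y_0=\infty$ and $E_*=0$. Letting $R\to\infty$ in \eqref{mv} gives
\[
\ell(\tau)^2+\int y^2\rho(\tau)\le C\ell(\tau_0)^2\qquad\text{for all }\tau,\tau_0 .
\]
So $C^{-1}\le K\le C$ and the variance is bounded. Since its second derivative is $2E$, it is constant. Thus $E=0$ and $\int yj=0$.

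Suppose that $\mathfrak m_\xi\le C\xi^{-p}$ for $\xi\ge1$ at all times, with $p\ge2$ and $p\ne6$. This holds for $p=2$. Then $\mathcal R_R\le CR^{-2p'}$, where $2p'=\min\{20,2+3p\}$. We integrate \eqref{conca} against a bump function of width $h=R^{p'}$ and use $0\le V_R\le C$. For large $R$ and every $\tau_0$ this gives
\[
\int_{|\tau-\tau_0|\le h}D_R\,d\tau\le C\big(h^{-1}+hR^{-2p'}\big)\le CR^{-p'}.
\]
For $\zeta\in C_c^\infty(0,\infty)$, the function $g=\int\zeta(y/R)\rho$ satisfies $|g|\le CR^2D_R$ and $|g'|\le CD_R$. Since $h\ge R^2$, it follows that $|g(\tau_0)|\le CR^{-p'}$. So we may replace $p$ by $p'$. Three such steps give $p=4,7,10$, which proves \eqref{unif}. The last claim is Lemma \ref{Lem-smooth}. \hfill$\square$

\section{Third order virial functional and rigidity}\label{Sec-third}

\subsection{Third order virial identity}

We return to the time $t$. Write \eqref{red} as $\psi_t=iF$, where
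\[
F=-H\psi,\qquad H=-\partial_r^2+W,\qquad W=y^{-2}-y^{-1}\rho .
\]
Set $p=\re(\bar\psi F)=\im(\bar\psi\psi_t)$ and
\[
\chi=3\nu y^{1/3},\qquad w=\chi_r=y^{-2/3},\qquad \gamma=\frac\chi y,\qquad \kappa=2+\frac5{18\nu^2}.
\]
With $A=-i(\chi\partial_r+\frac12w)$, define
\[
J_1=\langle\psi,A\psi\rangle=\int\chi j,\qquad
J_3=\re\langle H\psi,A\psi\rangle+\int w_rj-\frac12\int\gamma\rho j .
\]

\begin{theorem}\label{Thm-id}
If $m\ge5$ and $u$ is continuous in $\Sigma^4$, then
\begin{align}
\frac{dJ_1}{dt}&=-2\int w\Big(p-\frac\kappa{y^2}\rho\Big),\label{J1}\\
\frac{dJ_3}{dt}&=2\int w\Big(|F|^2-\frac\kappa{y^2}p+\frac{2j^2}y\Big).\label{J3}
\end{align}
\end{theorem}

{\bf Proof.} By Hardy's inequality for equivariant functions, $r^{l-4}\partial_r^l\psi\in L^2$ for $0\le l\le4$. Together with the decay in $\Sigma^4$, this justifies the integrations by parts below. It also shows that $J_1$ and $J_3$ are bounded on bounded sets of $\Sigma^4$.

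A direct computation gives
\[
i[H,A]=-2\partial_rw\partial_r-\tfrac12w_{rr}-\chi W_r=wH+Hw+\mathsf b,\qquad
\mathsf b=\tfrac12w_{rr}-2wW-\chi W_r .
\]
For our weight $\gamma_r=-2w/y$, and
\[
\mathsf b=\frac{2\kappa w}{y^2}+\mathsf b_1,\qquad \mathsf b_1=\gamma\rho_r+\frac12\gamma_r\rho .
\]
Since $\int\mathsf b_1\rho=0$, the formula $\frac d{dt}J_1=\langle\psi,i[H,A]\psi\rangle$ yields \eqref{J1}.

Next, $\chi W_t=-\gamma\rho_t$, so
\[
\frac d{dt}\re\langle H\psi,A\psi\rangle=\re\big\langle H\psi,(2wH+[H,w]+\mathsf b)\psi\big\rangle-\int\gamma\rho_tj .
\]
As $[H,w]=-2w_r\partial_r-w_{rr}$, we have $\re\langle H\psi,[H,w]\psi\rangle=-\frac d{dt}\int w_rj$. Therefore
\[
\frac d{dt}\Big(\re\langle H\psi,A\psi\rangle+\int w_rj\Big)=2\int w\Big(|F|^2-\frac\kappa{y^2}p\Big)-\int\mathsf b_1p-\int\gamma\rho_tj .
\]
Any function $\psi(t,r)$ satisfies $(\rho j)_t-(\rho p)_r=2(\rho_tj-\rho_rp)$. Multiplying by $\gamma/2$ and integrating, we get
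\[
\frac12\frac d{dt}\int\gamma\rho j=\int\gamma\rho_tj-\int\mathsf b_1p .
\]
We subtract the last two identities. Since $\rho_t=-2j_r$,
\[
-2\int\gamma\rho_tj=-2\int\gamma_rj^2=4\int\frac{wj^2}y ,
\]
and \eqref{J3} follows. \hfill$\square$

\medskip
In the rest of this section $m_n\to\infty$, and $\psi_n$ is a solution of spin $m_n$ as in Corollary \ref{Cor-loc}. The bounds \eqref{unif} are uniform in $n$ and $t$.

\subsection{Mass quantization}

\begin{proposition}\label{Prop-mass}
We have $M(\psi_n)\to4\sqrt3$.
\end{proposition}

{\bf Proof.} It suffices to prove this along a subsequence. For each $n$ the function $J_3$ is bounded. After a time translation, $J_3(0)\ge\sup J_3-1/n$. Put
\[
\mathcal T_n=\int w\Big(|F|^2-\frac\kappa{y^2}p\Big),\qquad [f]_s=\frac2{s^2}\int_0^s(s-t)f(t)\,dt .
\]
By \eqref{J3}, $\int_0^s\mathcal T_n\,dt\le1/n$ for all $s>0$. Hence $\limsup_n[\mathcal T_n]_s\le0$.

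{\bf Step 1. Passage to the limit.} Decompose $\psi_n(0)$ as in Subsection \ref{Sub-prof}. If $r_n/\nu_n\to y_*\in(0,\infty)$, every weak limit of $\psi_n(t,r_n+x)$ is an $L^\infty_tH^1_x$ solution of
\begin{equation}\label{1d}
iU_t+U_{xx}-y_*^{-2}U+y_*^{-1}|U|^2U=0,\qquad x\in\R .
\end{equation}
Such solutions are determined by their initial data. So \eqref{complete} and \eqref{L4} hold at every time with the same centers, and the profiles $U^k(t)$ solve \eqref{1d} with $y_*=y_k$. The numbers $M_k$ and $E_k$ are conserved. Let
\[
F^k=-iU^k_t,\qquad P_k=\re\langle U^k,F^k\rangle=N_k-K_k-\mu_kM_k,\qquad G_k=\|F^k\|_{L^2}^2-2\mu_kP_k,
\]
where $G_k$ may be $+\infty$. By \eqref{GN1}, $P_k\le(4a_k^2-1)\mu_kM_k$. Thus $G_k\ge0$ if $a_k\le\frac12$.

An integration by parts gives
\[
-\int\frac{wp}{y^2}=\int y^{-8/3}\Big(|\psi_r|^2+\Big(1-\frac{44}{9\nu^2}\Big)\frac\rho{y^2}-\frac{\rho^2}y\Big).
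\]
Since $\rho\le C$, the integrand on the right is nonnegative for small $y$. The integral of its negative part over $y\ge Y$ tends to $0$ uniformly as $Y\to\infty$. Hence $\mathcal T_n\ge-C$. By \eqref{L4} and lower semicontinuity,
\[
\liminf_n\mathcal T_n(t)\ge\sum_{a_k>1/2}\mu_k^{1/3}G_k(t).
\]
Fatou's lemma now gives
\begin{equation}\label{sumG}
\sum_{a_k>1/2}\mu_k^{1/3}[G_k]_s\le0\qquad\text{for all }s>0 .
\end{equation}

{\bf Step 2. Lower bound for each profile.} We have $P_k=2\mu_kM_k-3E_k+\frac12(4K_k-N_k)$. So Lemma \ref{Lem-1d} gives
\begin{equation}\label{Pk}
\liminf_{s\to\infty}[P_k]_s\ge2\mu_kM_k-3E_k .
\end{equation}
Let $b_k=E_k/(\mu_kM_k)$, so that $b_k\ge1-a_k^2$ by \eqref{GN1}. By the Cauchy--Schwarz inequality, $G_k\ge\mu_k^2M_k\,z(z-2)$, where $z=P_k/(\mu_kM_k)$. Jensen's inequality and \eqref{Pk} yield
\begin{equation}\label{Gk}
\liminf_{s\to\infty}\mu_k^{1/3}[G_k]_s\ge-\mu_k^{7/3}M_k\Theta(b_k),\qquad
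\Theta(b)=\begin{cases}3b(2-3b),&b\le\frac13,\\ 1,&b\ge\frac13.\end{cases}
\end{equation}

Since $N=2K\ge c$, there is at least one profile. Since $\sum E_k\le0$, we may assume $E_1\le0$, and then $a_1\ge1$. The other profiles satisfy $\sum_{k\ne1}a_k\le1-\delta$. They therefore have $E_k>0$, and at most one of them has $a_k>\frac12$.

{\bf Step 3. The case $E_1<0$ is impossible.} Let $b=-b_1\in(0,a_1^2-1]$. For $k=1$ the right side of \eqref{Gk} is $3\mu_1^{7/3}M_1b(2+3b)>0$. This contradicts \eqref{sumG}, unless there is a second profile with $a_2>\frac12$ and
\[
\mu_2^{7/3}M_2\Theta(b_2)\ge3\mu_1^{7/3}M_1b(2+3b).
\]
But $E_1+E_2\le0$, that is, $\mu_2M_2b_2\le\mu_1M_1b$. So we would have
\begin{equation}\label{bad}
\Big(\frac{a_1b}{a_2b_2}\Big)^{4/3}\frac{\Theta(b_2)}{3b_2(2+3b)}\ge1 .
\end{equation}
The left side is increasing in $a_1$ and $b$, and decreasing in $b_2$. Write $a_2=1-x$ with $0<x<\frac12$. Then $a_1\le1+x$, $b\le2x+x^2$ and $b_2\ge2x-x^2$. It suffices to disprove \eqref{bad} when these three are equalities. In that case
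\[
\frac{a_1b}{a_2b_2}=\varrho(x):=\frac{(1+x)(2+x)}{(1-x)(2-x)} .
\]
The function $\log\varrho$ is convex on $[0,1)$, hence so is every positive power of $\varrho$.

Let $x\le\frac15$. Since $\varrho(\frac15)^{2/3}=(\frac{11}6)^{2/3}<\frac32$, convexity gives $\varrho^{2/3}\le1+\frac52x$. Also $\Theta(b_2)\le6b_2/(1+\frac32b_2)$. So the left side of \eqref{bad} is at most
\[
\frac{(1+\frac52x)^2}{(1+\frac32b)(1+\frac32b_2)}=\frac{(1+\frac52x)^2}{(1+3x)^2-\frac94x^4}<1 .
\]
Let $\frac15\le x\le\frac12$. Then $\Theta\le1$ and $3b_2(2+3b)=x(12+30x-9x^3)\ge\frac{35}2x$. The inequality $\varrho^{4/3}<\frac{35}2x$ holds at both endpoints, because $\frac94<\frac72$ and $5^{4/3}<\frac{35}4$. By convexity it holds in between. So \eqref{bad} fails in both cases.

{\bf Step 4. Conclusion.} We now know that $E_1=0$, so $U^1$ is the only profile. Then
\[
K(\psi_n(0))=\tfrac12N(\psi_n(0))\to\tfrac12N_1=K_1+\mu_1M_1 .
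\]
Hence the integral of $y^{-2}\rho$ over $|r-r_n^1|\ge X$ tends to $0$ as $n\to\infty$ and then $X\to\infty$. Since $\int y^2\rho\le C$, the same holds for $\rho$. Thus $M(\psi_n)\to M_1$.

By scaling we may assume $y_1=1$. Then
\[
G_1=\|F^1-2U^1\|_{L^2}^2+2(P_1-2M_1).
\]
By \eqref{sumG} and \eqref{Pk}, there are times $t_l$ such that $f_l=U^1(t_l)$ satisfies
\[
f_l''-3f_l+|f_l|^2f_l\to0\quad\text{in }L^2(\R).
\]
Every nonzero weak limit of translates of $f_l$ therefore equals $S$ up to a phase and a translation. As $M_1<8\sqrt3$, the profile decomposition of $f_l$ contains at most one such limit. So $\limsup\int|f_l|^4\le16\sqrt3$. On the other hand, pairing the last display with $f_l$ and using $E_1=0$ gives $\int|f_l|^4\to4M_1$. Hence $M_1\le4\sqrt3$. Since $a_1\ge1$, the proof is complete. \hfill$\square$

\subsection{Geometrical decomposition and monotonicity}

We drop the index $n$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $n\to\infty$, uniformly in $t$.

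By Proposition \ref{Prop-mass} and Lemma \ref{Lem-lim}, each $\psi(t)$ is within $o(1)$ of $q$ in $H^1(0,\infty)$ after a rescaling and a phase rotation. Let $\Lambda=\frac12+r\partial_r$. By Lemma \ref{Lem-lim}$(iii)$, $\nu^{-1}\Lambda q-q'\to0$ in $L^2$. So the implicit function theorem applies uniformly in $n$ in the variables $(\nu\log\lambda,\theta)$, the required bounds being given by \eqref{qdecay}. We obtain $C^1$ functions $\lambda(t)$ and $\theta(t)$, with $C^{-1}\le\lambda\le C$, such that
\[
\psi(t,r)=e^{i\theta}\lambda^{-1/2}f(t,r/\lambda),\qquad f=q+\ve,\qquad \ve=\ve_1+i\ve_2,
\]
and
\begin{equation}\label{ortho}
\langle q',\ve_1\rangle=\langle q,\ve_2\rangle=0,\qquad \|\ve\|_{H^1}+\|y^2\ve\|_{L^2}=o(1).
\end{equation}
The weighted bound follows by interpolation with \eqref{unif}. We use the norm
\[
\|\ve\|_X^2=\int w\Big(|\ve_{rr}|^2+(1+y^{-2})\big(|\ve_r|^2+y^{-2}|\ve|^2\big)\Big).
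\]

Let $ds=dt/\lambda^2$, $\alpha=\nu\lambda_s/\lambda$ and $\beta=\theta_s-2$. Then
\begin{equation}\label{eps}
\ve_s=iZ-i\beta f+\alpha\nu^{-1}\Lambda f,\qquad Z=Z_1+iZ_2:=f_{rr}-(2+y^{-2})f+y^{-1}|f|^2f .
\end{equation}
Note that $Z=0$ when $\ve=0$. Differentiating the orthogonality conditions and using \eqref{qdecay}, we get
\begin{equation}\label{mod}
|\alpha|+|\beta|\le C\|\ve\|_X .
\end{equation}

\begin{lemma}[Coercivity]\label{Lem-coer}
For large $n$ and all $t$,
\[
\mathcal Q:=\re\int w\bar Z\big(Z+(2-\kappa y^{-2})\ve\big)\ge c\|\ve\|_X^2 .
\]
\end{lemma}

{\bf Proof.} Write $Z=Z^0+\mathcal N_1+\mathcal N_2$ and $Z+(2-\kappa y^{-2})\ve=\tilde Z^0+\mathcal N_1+\mathcal N_2$, where
\begin{align*}
Z^0&=\ve_{rr}-(2+y^{-2})\ve,& \tilde Z^0&=\ve_{rr}-(1+\kappa)y^{-2}\ve,\\
\mathcal N_1&=y^{-1}q^2(3\ve_1+i\ve_2),& |\mathcal N_2|&\le Cy^{-1}(q+|\ve|)|\ve|^2 .
\end{align*}
Integration by parts gives $\re\int w\overline{Z^0}\tilde Z^0=\mathcal Q_0(\ve)+O(\nu^{-2})\|\ve\|_X^2$, with
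\[
\mathcal Q_0(\ve)=\int w\Big(|\ve_{rr}|^2+\Big(2+\frac{2+\kappa}{y^2}\Big)|\ve_r|^2+\frac{1+\kappa}{y^2}\Big(2+\frac1{y^2}\Big)|\ve|^2\Big)\ge\|\ve\|_X^2 .
\]
In $L^2(w\,dr)$, the functions $\ve_{rr}$, $y^{-2}\ve$ and $\mathcal N_1$ are $O(\|\ve\|_X)$. The function $\mathcal N_2$ is $o(1)\|\ve\|_X$, because $\|\ve\|_{L^\infty}=o(1)$. Moreover,
\[
\int w|\ve||\mathcal N_2|\le C\sup_r\big(wy^{-1}|\ve|^2\big)\int(q+|\ve|)|\ve|=o(1)\|\ve\|_X^2 ,
\]
since $wy^{-1}|\ve|^2\le2\int wy^{-1}|\ve||\ve_r|\le\|\ve\|_X^2$. Thus
\[
\mathcal Q=\mathcal Q_0(\ve)+\mathcal Q_1(\ve)+o(1)\|\ve\|_X^2,\qquad
\mathcal Q_1(\ve)=\re\int w\overline{\mathcal N_1}(Z^0+\tilde Z^0+\mathcal N_1).
\]

Suppose the lemma fails. Then there is a sequence $\eta_n=\ve/\|\ve\|_X$, with $n\to\infty$, such that $\limsup(\mathcal Q_0+\mathcal Q_1)(\eta_n)\le0$. Along a subsequence, $\eta_n(\bar r+\cdot)$ converges weakly in $H^2_{\rm loc}$ to some $\eta\in H^2(\R)$. The form $\mathcal Q_0$ is lower semicontinuous, and $\mathcal Q_1$ passes to the limit by \eqref{qdecay}. Since $y\to1$ and $\kappa\to2$, we obtain
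\[
\big\|\eta''-3\eta+S^2(3\re\eta+i\im\eta)\big\|_{L^2(\R)}^2\le0 .
\]
The kernels of $\partial_x^2-3+3S^2$ and $\partial_x^2-3+S^2$ in $L^2(\R)$ are spanned by $S'$ and $S$. So \eqref{ortho} gives $\eta=0$. Then $\mathcal Q_1(\eta_n)\to0$ while $\mathcal Q_0(\eta_n)\ge1$, a contradiction. \hfill$\square$

\medskip
Let $g=w(2-\kappa y^{-2})q$, and define the modified virial functional
\[
\mathscr J=J_3+2\lambda^{-2}J_1-2\lambda^{-8/3}\langle g,\ve_2\rangle .
\]

\begin{theorem}[Monotonicity]\label{Thm-mono}
For large $n$, we have $\frac d{dt}\mathscr J\ge c\|\ve\|_X^2$ on $\R$.
\end{theorem}

{\bf Proof.} By Theorem \ref{Thm-id} and a change of variables,
\begin{equation}\label{m1}
\begin{aligned}
\frac{dJ_3}{dt}+\frac2{\lambda^2}\frac{dJ_1}{dt}
&\ge2\re\int w\,\overline{(F-2\lambda^{-2}\psi)}\,(F-\kappa y^{-2}\psi)\\
&=2\lambda^{-14/3}\big(\mathcal Q+\langle g,Z_1\rangle\big).
\end{aligned}
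\end{equation}
Identity \eqref{J1} for the solution $e^{2it}q$ says that $\langle g,q\rangle=0$. By \eqref{qdecay} and dominated convergence, $(y^5+y^{-5})g\to0$ in $L^2$. Hence \eqref{eps} and \eqref{mod} give
\begin{equation}\label{m2}
\begin{aligned}
\frac d{dt}\big(\lambda^{-8/3}\langle g,\ve_2\rangle\big)
&=\lambda^{-14/3}\Big(\langle g,Z_1\rangle-\beta\langle g,\ve_1\rangle+\frac\alpha\nu\big\langle g,(\Lambda-\tfrac83)\ve_2\big\rangle\Big)\\
&=\lambda^{-14/3}\big(\langle g,Z_1\rangle+o(1)\|\ve\|_X^2\big).
\end{aligned}
\end{equation}
It remains to differentiate the factor $2\lambda^{-2}$. Since $\int yj=0$ by \eqref{unif},
\[
J_1\frac d{dt}(2\lambda^{-2})=-12\alpha\lambda^{-14/3}\int(y^{1/3}-y)\big(q\,\partial_r\ve_2-q'\ve_2+\im(\bar\ve\ve_r)\big).
\]
The weight vanishes at $y=1$. So, by \eqref{qdecay}, the first two terms of the integral are $o(1)\|\ve\|_X$. The third is at most
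\[
\|(y^{2/3}+y^{4/3})\ve\|_{L^2}\|y^{-1/3}\ve_r\|_{L^2}=o(1)\|\ve\|_X
\]
by \eqref{ortho}. In view of \eqref{mod}, the whole expression is $o(1)\|\ve\|_X^2$. Together with \eqref{m1}, \eqref{m2} and Lemma \ref{Lem-coer}, this proves the theorem. \hfill$\square$

\section{Proof of main results}\label{Sec-main}

\subsection{Proof of Theorem \ref{Thm-L}}

Suppose that the theorem fails for some $\delta$. Then there are $m_n\to\infty$ and counterexamples $\psi_n$. We normalize them as in Corollary \ref{Cor-loc} and fix a large $n$.

The functional $\mathscr J$ is bounded on $\R$. By Theorem \ref{Thm-mono}, $\|\ve\|_X\to0$ along a sequence of times. Since $\int y^8|\ve|^2\le C$, also $\|\ve\|_{L^2}\to0$ along this sequence. So $M(\psi_n)=M_*$, and \eqref{opt} gives $\psi_n(t)=e^{i\omega t}\psi_n(0)$. Consequently $\psi_n(0)$ is an $L^2$ limit of functions $e^{i\theta}\lambda^{-1/2}q(\cdot/\lambda)$ with $C^{-1}\le\lambda\le C$. It is therefore one of them, a contradiction. \hfill$\square$

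\subsection{Proof of Theorem \ref{Thm-B}}

Let $\tau_*=2T/\nu$. By assumption, \eqref{hyp} holds for some $y_0>0$ on an interval $I=[\tau_1,\tau_*)$. Constants may now depend on $u$ and $m$. We use that $H^1_m$ embeds compactly in $L^4$, and that solutions are unique in $L^\infty_tH^1_x$ (see \cite{C03}). Thus solutions that are bounded in $H^1_m$, and whose data converge weakly, converge to the solution with the limiting data. The convergence is weak in $H^1$ and strong in $L^4$, uniformly on bounded time intervals.

{\bf Step 1. The exterior region.} By the local theory and scaling, $\ell(\tau)\le C(\tau_*-\tau)^{1/2}$. So for small $h$ and $R=C_3\sqrt h$, Lemma \ref{Lem-conca} applies on $[\tau_*-3h,\tau_*)$. Since $V_R\le Ch$, it gives $cD_R\le-V_R''+C/h$. Integrating against a bump function, we get $\int_{\tau_*-2h}^{\tau_*-h}D_R\,d\tau\le C$. The Cauchy--Schwarz inequality and a dyadic summation yield
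\begin{equation}\label{ext}
\int_{\tau_*-h}^{\tau_*}\Big(\int_{y\ge C_3\sqrt h}\ee\Big)^{1/2}d\tau\le C\sqrt h .
\end{equation}
This has two consequences. First, it bounds the flux of mass through the shell $\Gamma\sqrt h\le y\le2\Gamma\sqrt h$. For $\Gamma\ge C_3$ we obtain
\begin{equation}\label{flux}
\frac{\M_c}{2\pi\nu}\le\int_{y\le2\Gamma\sqrt h}\rho(\tau_*-h)+\frac C\Gamma .
\end{equation}
Second, let $\zeta$ be smooth and radial, vanishing near $0$ and equal to $1$ near infinity. By \eqref{ext} and the bound $\rho(r)\le C\|\psi_r\|_{L^2(r,\infty)}$, we have $(i\partial_t+\Delta)(\zeta u)\in L^1((0,T);L^2)$. So $\zeta u(t)$ converges in $L^2$. Hence there is $u^*\in L^2$ with
\begin{equation}\label{ustar}
u(t)\to u^*\quad\text{in }L^2(|x|\ge R)\quad\text{for every }R>0 .
\end{equation}

{\bf Step 2. A global limit.} By Theorem \ref{Thm-KK}, there are $\tau_n\to\tau_*$ such that $\ell_n=\ell(\tau_n)$ and $h_n=\tau_*-\tau_n$ satisfy $\ell_n^2/h_n\to0$. Set
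\[
\psi_n(\tau,r)=\ell_n^{1/2}\psi(\tau_n+\ell_n^2\tau,\ell_nr).
\]
Fix $s>0$ and let $|\tau-\tau_n|\le s\ell_n^2$. We apply Theorem \ref{Thm-mv} with $R$ a large fixed multiple of $\ell_n$, first at the base time $\tau_n$ and then at the base time $\tau$. For large $n$ this gives
\[
C^{-1}\ell_n\le\ell(\tau)\le C\ell_n ,
\]
with $C$ independent of $s$. So a subsequence of $\psi_n$ converges to an $H^1$ solution $\psi_\infty$ on $\R$. It satisfies $E(\psi_\infty)\le0$, $N(\psi_\infty(0))=2$ and $M(\psi_\infty)\le(2-\delta)M_*$. By Theorem \ref{Thm-L}, $M(\psi_\infty)=M_*$. Hence
\begin{equation}\label{core}
\limsup_n\int_{y\le Y\ell_n}\rho(\tau_n)\le M_*\qquad\text{for every }Y .
\end{equation}

{\bf Step 3. The concentrated mass.} Let $R_n=(h_n/2L)^{1/2}$. For $C\ell_n\le R\le R_n$, Theorem \ref{Thm-mv} gives
\[
\int\varphi(y/R)\rho(\tau_n)\le C\big(\ell_n^2R^{-2}+E_*R^2\big).
\]
We sum over $R=2^{-i}R_n\ge Y\ell_n$, and use $R=R_n$ once more for the region $y\ge R_n$. For large $Y$ this yields
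\[
\int_{Y\ell_n\le y\le2\Gamma\sqrt{h_n}}\rho(\tau_n)\le\frac C{Y^2}+C_\Gamma\Big(\frac{\ell_n^2}{h_n}+h_n\Big).
\]
We combine this with \eqref{flux} and \eqref{core}, and let $n\to\infty$, then $Y,\Gamma\to\infty$. We obtain $\M_c\le\M_m$.

{\bf Step 4. Convergence at all times.} Let $t_n\to T$ be arbitrary, and let $f$ be a weak limit in $H^1$ of $f_n=\lambda(t_n)u(t_n,\lambda(t_n)\cdot)$. Since $\mathcal E(f_n)\to0$,
\[
\|f\|_{L^4}^4=2\|\na Q_m\|_{L^2}^2,\qquad \mathcal E(f)\le0,\qquad \|f\|_{L^2}^2\le\M_c\le\M_m .
\]
By \eqref{opt} and Theorem \ref{Thm-L}, $f=e^{i\theta}Q_m$, the scale being fixed by the $L^4$ norm. In particular $\M_c=\M_m$ and $\na f_n\to\na f$ in $L^2$. So there is $\theta(t)$ such that $e^{-i\theta(t)}\lambda(t)u(t,\lambda(t)\cdot)$ converges to $Q_m$, strongly in $\dot H^1$ and weakly in $L^2$. For fixed $R$ it follows that
\[
\int_{|x|\le R}|u(t)-Q_{\lambda(t),\theta(t)}|^2dx=\int_{|x|\le R}|u(t)|^2dx-\M_m+o(1)\qquad\text{as }t\to T .
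\]
Together with \eqref{ustar} and $\M_c=\M_m$, this shows that the first two terms of \eqref{res-B} tend to $0$.

Finally, suppose that $T-t_n\le C\lambda(t_n)^2$ along a sequence. The solutions $u_n$ with data $f_n$ then blow up by time $C$. Let $s_n\le C$ be the first time at which $\|\na u_n\|_{L^2}=2\|\na Q_m\|_{L^2}$. Since $u_n$ is bounded in $H^1$ on $[0,s_n]$, we have $\|u_n(s_n)\|_{L^4}\to\|Q_m\|_{L^4}$. As $\mathcal E(u_n)\to0$, this gives $\|\na u_n(s_n)\|_{L^2}\to\|\na Q_m\|_{L^2}$, a contradiction. \hfill$\square$

\subsection{Proof of Theorem \ref{Thm-G} and Corollary \ref{Cor}}

{\bf Proof of Theorem \ref{Thm-G}.} The function $v=P_0u$ solves \eqref{NLS} in $\Sigma_m$ on $(-\infty,0)$. The map $P_0$ is an $L^2$ isometry at each time, and it is a bijection on free $L^2$ solutions.

If $v$ does not blow up at time $0$, then $v(t)-e^{it\Delta}v(0)\to0$ in $L^2$, and the first alternative holds. Otherwise Theorem \ref{Thm-B} applies to $v$, because the quantity in our assumption is the concentrated mass of $v$. It gives
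\[
v(t)=Q_{\tilde\lambda(t),\tilde\theta(t)}+e^{it\Delta}v^*+o_{L^2}(1),\qquad \tilde\lambda(t)^2=o(|t|),\qquad t\to0 .
\]
Put $\lambda(t)=t\tilde\lambda(-1/t)$ and $\theta(t)=\tilde\theta(-1/t)$. Inverting $P_0$, we get
\[
u(t)=e^{i|x|^2/4t}Q_{\lambda(t),\theta(t)}+e^{it\Delta}u_++o_{L^2}(1),\qquad t\to\infty .
\]
Since $\lambda(t)^2=o(t)$, the factor $e^{i|x|^2/4t}$ can be removed. \hfill$\square$

\medskip
{\bf Proof of Corollary \ref{Cor}.} $(i)$ By \eqref{pc} it suffices to treat the blow-up case. If $u^*=0$, then $\|u\|_{L^2}^2=\M_m$ by Theorem \ref{Thm-B}. We conclude by the argument of Merle \cite{M93} and Banica \cite{B04}.

Let $\phi=\min\{|x|^2,R^2\}$. By \eqref{GN2}, $\mathcal E(e^{is\phi}u)\ge0$ for all real $s$. This gives
\[
\Big|\frac d{dt}\int\phi|u|^2dx\Big|\le C\Big(\int\phi|u|^2dx\Big)^{1/2},
\]
with $C$ independent of $R$. The integral tends to $0$ as $t\to T$. Hence $\|xu(t)\|_{L^2}\le C(T-t)$. So $P_T^{-1}u$ has bounded variance as $t\to\infty$, and therefore zero energy. Now apply \eqref{opt} and Theorem \ref{Thm-L}.

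$(ii)$ Suppose that $u$ is global forward in time. The virial identity gives $\|xu(t)\|_{L^2}^2=O(t)$. So the mass in $|x|\ge Rt$ tends to $0$ for every $R>0$, which forces $u_+=0$ in Theorem \ref{Thm-G}. Then $(i)$ applies. Negative times are treated in the same way. \hfill$\square$

\section{Appendix}

\begin{theorem}[Kwak and Kwon {\cite[Theorem 1.1]{KK26}}]\label{Thm-KK}
If an $L^2$ solution to \eqref{NLS} blows up at time $T<\infty$, then for every $\ve>0$
\[
\limsup_{t\to T}\sup_{x_0\in\R^2}\int_{x_0+[-\ve\sqrt{T-t},\,\ve\sqrt{T-t}]^2}|u(t)|^2dx\ge\|Q\|_{L^2}^2 .
\]
\end{theorem}

For $H^1$ solutions the integral is at most $C\ve\sqrt{T-t}\,\|\na u(t)\|_{L^2}$, by the H\"older and Gagliardo--Nirenberg inequalities. Hence $\limsup_{t\to T}\sqrt{T-t}\,\|\na u(t)\|_{L^2}=\infty$. This is the only consequence that we use.

The following gain of regularity from decay is classical, see \cite{HNT87,C03}.

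\begin{lemma}\label{Lem-smooth}
Let $u$ solve \eqref{NLS} on $\R$, with $\|u(t)\|_{H^1}+\||x|^4u(t)\|_{L^2}$ bounded. Then $u$ is bounded and continuous in $\Sigma^4$.
\end{lemma}

{\bf Proof.} Fix $t_0$, and let $\phi=|x|^2/4(t-t_0)$ and
\[
\mathcal G=x+2i(t-t_0)\na=2i(t-t_0)e^{i\phi}\na e^{-i\phi}.
\]
This operator commutes with $i\partial_t+\Delta$. The Leibniz rule and interpolation give
\[
\|\mathcal G^4(|u|^2u)\|_{L^{4/3}}\le C\|u\|_{L^4}^2\|\mathcal G^4u\|_{L^4},
\]
where $\mathcal G^4$ stands for all products of four components. Strichartz estimates on short intervals then yield $\|\mathcal G^4u(t_0+1)\|_{L^2}\le C\||x|^4u(t_0)\|_{L^2}$. So $e^{-i|x|^2/4}u(t_0+1)$ is bounded in $\Sigma^4$. Multiplication by $e^{i|x|^2/4}$ is bounded on $\Sigma^4$, and continuity follows from the local theory in this space. \hfill$\square$

\begin{lemma}\label{Lem-1d}
Every $H^1$ solution $U$ of \eqref{1d} satisfies
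\[
\liminf_{s\to\infty}\frac2{s^2}\int_0^s(s-t)\,\mathcal V(t)\,dt\ge0,\qquad
\mathcal V=\int_\R\big(4|U_x|^2-y_*^{-1}|U|^4\big).
\]
\end{lemma}

{\bf Proof.} The solution is bounded in $H^1$. Take $\phi\in C_c^\infty(\R)$ with $\phi\ge0$, $\phi''\le2$ and $\phi=x^2$ on $[-1,1]$. Let $V=\int R^2\phi(x/R)|U|^2$ with $R\ge1$. The virial identity and the local conservation of mass give, for $t\ge0$,
\[
V''\le2\mathcal V+C\int_{|x|\ge R}|U|^2\le2\mathcal V+C\int_{|x|\ge R/2}|U(0)|^2+\frac{Ct}R .
\]
Take $R=\Gamma s$. By dominated convergence, $V(0)=o(s^2)$ and $V'(0)=o(s)$ as $s\to\infty$. Since
\[
0\le V(s)=V(0)+sV'(0)+\int_0^s(s-t)V''dt,
\]
the lower limit in the statement is at least $-C/\Gamma$. Let $\Gamma\to\infty$. \hfill$\square$

\end{document}
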